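\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{knownthm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prob}{Problem}
\renewcommand{\theknownthm}{\Alph{knownthm}}
\renewcommand{\theprob}{\Roman{prob}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Kolmogorov's divergence theorem for polynomial projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kolmogorov's theorem on divergent Fourier series to arbitrary projections onto trigonometric polynomials and to the orthogonal polynomials of an arbitrary determinate measure. A sequence of projections can converge almost everywhere on a given set for all integrable functions exactly when this set, less a null set, has logarithmic capacity smaller than one. The proofs rest on Christoffel function estimates and a Hardy space argument on the real line.
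\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $\T=\R/2\pi\Z$, let $m$ be the normalized Lebesgue measure on $\T$, and let $\cT_n$ be the space of trigonometric polynomials of degree at most $n$. The words ``almost everywhere'' refer to Lebesgue measure unless another measure is named.

Fourier sums can diverge in the norms of $C(\T)$ and $L^1(\T)$. By the Lozinskii--Kharshiladze theorem, the same is true of every sequence of bounded projections onto the spaces $\cT_n$, see Chapter 9 in \cite{DL}. Privalov \cite{Privalov} extended the divergence in norm to polynomial systems of asymptotically minimal degree. For operators on continuous functions there are also pointwise results: Erd\H{o}s and V\'ertesi \cite{EV} proved almost everywhere divergence of Lagrange interpolation with arbitrary nodes, and Hal\'asz \cite{Halasz} studied general projections. See \cite{Tao} for recent work on interpolation.

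Kolmogorov \cite{Kolmogorov} constructed an integrable function whose Fourier series diverges almost everywhere. The question of how general this phenomenon is has a long history, see \cite[p.~287]{Alexits} and \cite{Ulyanov}. Bochkarev \cite{Bochkarev75} proved that every uniformly bounded orthonormal system has a Fourier series that diverges on a set of positive measure. Kazarian \cite{Kazarian} showed that one cannot ask for divergence almost everywhere there. Later work \cite{Bochkarev18}, \cite{Devdariani} treats uniformly bounded biorthogonal systems. These theorems do not apply to general projections, which need not be partial sums of any series, or to general orthogonal polynomials, which need not be bounded. The averaging proof of the Lozinskii--Kharshiladze theorem does not apply either, because weak $L^1$ is not normable. To our knowledge, the following question has remained open.

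\begin{prob}\label{problem}
Is there a sequence of bounded projections $L_n$ of $L^1(\T)$ onto $\cT_n$ such that $L_nf\to f$ almost everywhere for every $f\in L^1(\T)$? If not, on which subsets of $\T$ is such convergence possible?
\end{prob}

We answer both questions. For a Borel set $E\subset\T$, let $\capa E$ be the logarithmic capacity of $\{e^{ix}\colon x\in E\}$. Then $\capa\T=1$ and $\capa E\ge\sin(\pi m(E)/2)$, see Chapter 5 in \cite{Ransford}. For an operator $L_n\colon L^1(\mu)\to\cT_n$, the symbol $\|L_n\|$ denotes its norm as a map into $C(\T)$.

\begin{thm}\label{thm_div}
Let $\mu$ be a finite Borel measure on $\T$, and let $L_n\colon L^1(\mu)\to\cT_n$, $n\ge1$, be bounded linear operators such that
\begin{align}\label{dimension}
\dim\{p\in\cT_n\colon L_np=p\}=(2-o(1))n,\quad n\to\infty.
\end{align}
\begin{enumerate}
\item[$(a)$] If $\limsup\|L_n\|^{1/n}\le1$, then there is $f\in L^1(\mu)$ such that $\sup_n|L_nf|=\infty$ almost everywhere.
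\item[$(b)$] Otherwise there is $f\in L^1(\mu)$ such that $\capa\{x\colon\sup_n|L_nf(x)|<\infty\}<1$.
\end{enumerate}
In both cases $L_nf$ diverges unboundedly on a set of positive Lebesgue measure.
\end{thm}

The de la Vall\'ee Poussin means show that $o(1)$ in \eqref{dimension} cannot be replaced by a fixed $\eps>0$. Part $(b)$ is sharp as well.

\begin{thm}\label{thm_conv}
Let $\Omega\subset\T$ be open and $\capa\Omega<1$. There are bounded projections $L_n$ of $L^1(\T)$ onto $\cT_n$ such that $L_nf(x)\to f(x)$ for every $f\in L^1(\T)$ and every Lebesgue point $x\in\Omega$ of $f$.
\end{thm}

Together these theorems solve Problem \ref{problem}.

\begin{corol}\label{cor_sets}
For a Borel set $E\subset\T$ the following are equivalent:
\begin{enumerate}
\item[$(a)$] there are bounded projections $L_n$ of $L^1(\T)$ onto $\cT_n$ such that $L_nf\to f$ almost everywhere on $E$ for every $f\in L^1(\T)$,
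\item[$(b)$] there is a Borel set $E'\subset E$ with $m(E\setminus E')=0$ and $\capa E'<1$.
\end{enumerate}
\end{corol}

For example, convergence is possible on every arc of length less than $2\pi$, but not on the whole circle. Condition $(b)$ is the negation of Ullman's carrier capacity condition from the theory of regular measures \cite{ST}.

\subsection{Polynomial systems}
Theorem \ref{thm_div} gives an almost everywhere counterpart of Privalov's theorem. It also has a version on an interval.

\begin{corol}\label{cor_bases}
Let $\{t_k\}_{k\ge1}$ be trigonometric polynomials with $\deg t_k\le(1+o(1))k/2$ that admit a biorthogonal system in $L^\infty(\T)$. Then the expansion of some $f\in L^1(\T)$ diverges unboundedly on a set of positive measure. If $\{t_k\}$ is orthonormal in $L^2(m)$, then the Fourier series of some $f\in L^1(\T)$ in this system diverges unboundedly almost everywhere.
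\end{corol}

\begin{corol}\label{cor_interval}
Let $\nu$ be a finite Borel measure on $[-1,1]$ with infinite support, and let $Q_n$ be bounded projections of $L^1(\nu)$ onto the algebraic polynomials of degree at most $n$. Then, for some $f\in L^1(\nu)$, we have $\sup_n|Q_nf|=\infty$ on a subset of $[-1,1]$ of positive Lebesgue measure.
\end{corol}

\subsection{Orthogonal polynomials on the real line}
Let $\mu=w\,dt+\mu_s$ be a probability measure on $\R$ with finite moments and infinite support, where $\mu_s$ is singular. Let $p_j$ be its orthonormal polynomials, and put
\begin{align*}
K_n(x,t)=\sum_{j=0}^{n-1}p_j(x)p_j(t),\qquad S_nf(x)=\int K_n(x,t)f(t)\,d\mu(t).
\end{align*}
The measure $\mu$ is determinate if no other measure has the same moments. Every compactly supported measure is determinate. Divergence of $S_nf$ is known for special weights, such as the Legendre weight \cite{Pollard} and generalized Jacobi weights \cite{Badkov}. Our next theorem needs no regularity of the weight.

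\begin{thm}\label{thm_op}
If $\mu$ is determinate, then there is $f\in L^1(e^{t^2}d\mu)$ such that $\sup_n|S_nf(x)|=\infty$ for almost every $x$ with $w(x)>0$.
\end{thm}

The factor $e^{t^2}$ ensures that the Fourier coefficients exist; for compact support the space is just $L^1(\mu)$. Determinacy is necessary: otherwise $\sum p_j(t)^2\le Ce^{|t|}$, see \cite{Akhiezer}, and every such expansion converges everywhere. The restriction to the absolutely continuous part cannot be dropped either. There are discrete measures for which the operators $S_n$ are uniformly bounded on continuous functions \cite{Obermaier}. By symmetry they are then uniformly bounded on $L^1(\mu)$, and all expansions converge at every atom.

We call $\xi$ a Lebesgue point of $\mu$ if $|\mu-w(\xi)\,dt|([\xi-r,\xi+r])=o(r)$ as $r\to0$. Almost every point is a Lebesgue point. The proof of Theorem \ref{thm_op} uses the following result.

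\begin{knownthm}[Eichinger, Luki\'c, Simanek, Theorem 1.2 in \cite{ELS}]\label{ELS}
Let $\mu$ be determinate and let $\xi$ be a Lebesgue point of $\mu$ with $w(\xi)>0$. Put $\tau_n=w(\xi)K_n(\xi,\xi)$. Then, locally uniformly in $s$ and $t$,
\begin{align*}
\frac{w(\xi)}{\tau_n}K_n\Big(\xi+\frac{s}{\tau_n},\xi+\frac{t}{\tau_n}\Big)\to\frac{\sin\pi(s-t)}{\pi(s-t)},\quad n\to\infty.
\end{align*}
\end{knownthm}

\subsection{A model problem on the line}
The next statement combines theorems of Saks \cite{Saks} and Nikishin \cite{Nikishin}; for the latter see also Chapter VI in \cite{GR}. We write $|E|$ for the Lebesgue measure of $E\subset\R$.

\begin{knownthm}[Saks, Nikishin]\label{SN}
Let $W\subset\R$ be measurable and let $\nu$ be a $\sigma$-finite measure. Let $U_n$ be linear operators from $L^1(\nu)$ to measurable functions on $W$, continuous with respect to local convergence in measure. Then either $\sup_n|U_nf|=\infty$ almost everywhere on $W$ for some $f\in L^1(\nu)$, or there are $E\subset W$ with $|E|>0$ and a constant $C$ such that
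\begin{align*}
|\{x\in E\colon\sup_n|U_nf(x)|>\lambda\}|\le C\|f\|_{L^1(\nu)}/\lambda,\quad f\in L^1(\nu),\ \lambda>0.
\end{align*}
\end{knownthm}

We exclude the second alternative by rescaling near a point of $E$. Let $\cS_k$ be the space of functions $g(t)=\int\varphi(\xi)e^{i\xi t}\,d\xi$ with $\varphi\in C_c^\infty(-k,k)$. Theorems \ref{thm_div} and \ref{thm_op} both reduce to the following statement.

\begin{thm}\label{thm_line}
There is no sequence of linear maps $A_k$, $k\ge1$, from $L^1(\R)$ to entire functions with all of the following properties:
\begin{enumerate}
\item[(i)] for all $k\ge1$ and $\eps>0$ there is $B=B(k,\eps)$ such that
\[
|A_kg(z)|\le B\|g\|_1e^{B|z|},\quad z\in\Cm,\qquad |A_kg(iy)|\le B\|g\|_1e^{(k+\eps)y},\quad y>0;
\]
\item[(ii)] there is $C$ such that $|\{s\in\R\colon\sup_k|A_kg(s)|>\lambda\}|\le C\|g\|_1/\lambda$ for all $g$ and $\lambda>0$;
\item[(iii)] $A_kg=g$ for $g\in\cS_k$.
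\end{enumerate}
\end{thm}

\begin{rem}
It suffices to have (i) and (ii) on a dense subspace of $L^1(\R)$, and (iii) on an $L^1$-dense subset of $\cS_k$. Indeed, $A_k$ extends by continuity because of (i), property (ii) survives by Fatou's lemma, and (iii) survives by continuity.
\end{rem}

Several ideas in the proofs come from earlier work. Estimates of polynomials at distance $1/n$ from the circle by Hardy space methods, and their localization by fast decreasing polynomials, are from the theory of Christoffel functions of M\'at\'e, Nevai and Totik \cite{MNT}, \cite{Totik}. Passing to entire limits of rescaled polynomials follows Lubinsky \cite{Lubinsky}. Testing on random sums of point masses goes back to Stein \cite{Stein} and Bochkarev \cite{Bochkarev75}. The last step in the proof of Theorem \ref{thm_line} is a variant of the classical argument with Fej\'er's polynomials, and is related to Newman's theorem \cite{Newman} that $H^1$ is not complemented in $L^1$.

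\subsection{Open problems}
Our proofs use many degrees of comparable size, and they use one complex variable. This leaves two questions.
\begin{prob}
Does Theorem \ref{thm_op} hold for every prescribed subsequence of the sums $S_n$?
\end{prob}
\begin{prob}
Does Theorem \ref{thm_div} hold for projections onto polynomials on a sphere of dimension at least two?
\end{prob}

\subsection{Structure of the paper}
Section \ref{sec_rescale} reduces Theorem \ref{thm_div} to Theorem \ref{thm_line}, which is proved in Section \ref{sec_line}. Section \ref{sec_op} deals with orthogonal polynomials. Theorem \ref{thm_conv} and the corollaries are proved in Section \ref{sec_conv}.

\section{Rescaling of projections. Proof of Theorem \ref{thm_div}}\label{sec_rescale}

For use in Corollary \ref{cor_interval} we prove a little more. Fix a nonzero trigonometric polynomial $q$, and replace \eqref{dimension} by
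\begin{align}\label{dimension_q}
\dim Y_n=(2-o(1))n,\qquad Y_n=\{p\in\cT_n\colon L_np=qp\}.
\end{align}
We may assume that $\mu\ge m$, since we can compose $L_n$ with the natural map $L^1(\mu+m)\to L^1(\mu)$. For functions on $\T$, the symbols $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the norms in $L^1(\mu)$ and $L^2(\mu)$.

\subsection{Preliminaries}\label{sec_green}
Let $G\subset\T$ be a nonempty finite union of closed nondegenerate arcs. Let $\omega$ be its equilibrium measure, and put
\begin{align*}
\gamma=-2\log\capa G,\qquad \Gamma(z)=\gamma+2\int\log\Big|2\sin\frac{z-t}{2}\Big|\,d\omega(t).
\end{align*}
By standard potential theory \cite{Ransford}, $\Gamma$ is continuous and nonnegative on the cylinder $\Cm/2\pi\Z$, vanishes on $G$, and is harmonic off $G$. The formula shows that $\Gamma(x+iy)$ is even in $y$, increases with $|y|$, and equals $|y|+\gamma+o(1)$ as $|y|\to\infty$. Hence, for $y>0$,
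\begin{align}\label{poisson}
\Gamma(x+iy)-y=\frac{y}{\pi}\int_\R\frac{\Gamma(t)\,dt}{(x-t)^2+y^2},\qquad\int_\T\Gamma(x+iy)\,dm(x)=y+\gamma .
\end{align}
The bounds for the Poisson kernel of the disc give
\begin{align}\label{harnack}
\gamma\tanh(y/2)\le\Gamma(x+iy)-y\le\gamma\coth(y/2),
\end{align}
and the maximum principle gives the Bernstein--Walsh inequality
\begin{align}\label{BW}
|p(z)|\le e^{n\Gamma(z)}\max_G|p|,\quad p\in\cT_n.
\end{align}
For $0<\eps\le1$, put $h_\eps(z)=(1+\eps)|z|$ if $z\in i\R$, and $h_\eps(z)=6|z|$ otherwise.

\begin{lemma}\label{lem_green}
There is a set $G^*\subset G$ with $m(\T\setminus G^*)\le2m(\T\setminus G)/\eps$ such that $\Gamma(x+z)\le h_\eps(z)$ for all $x\in G^*$ and $z\in\Cm$.
\end{lemma}
\begin{proof}
Since $\Gamma=0$ on $G$ and $\Gamma(x+iy)\ge\Gamma(x)$, we have
\begin{align*}
\int_G\Gamma(x+iy)\,dm\le\int_\T\big(\Gamma(x+iy)-\Gamma(x)\big)\,dm=y.
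\end{align*}
By \eqref{poisson}, the nonnegative function $\Gamma(x+iy)/y-1$ increases to a limit $D(x)$ as $y\downarrow0$. Monotone convergence gives $\int_GD\,dm\le m(\T\setminus G)$. So the set $G^*=\{x\in G\colon D(x)\le\eps\}$ has the required measure, and $\Gamma(x+iy)\le(1+\eps)|y|$ for $x\in G^*$. If $z=a+ib$ and $r=|z|$, then $t^2+r^2\le3((t-a)^2+r^2)$ for all real $t$. By monotonicity and \eqref{poisson},
\[
\Gamma(x+z)\le\Gamma(x+a+ir)\le3\Gamma(x+ir)\le6r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_transfer}
Let $x_0$ be a density point of $E\subset\R$. Let $u_N$ be continuous real functions such that $u_N(x_0+s/N)\to u(s)$ locally uniformly along a sequence $N\to\infty$. Then, along this sequence,
\[
|\{u>\lambda\}|\le\liminf N\,|\{x\in E\colon u_N(x)>\lambda\}|.
\]
\end{lemma}
\begin{proof}
Let $F\subset\{u>\lambda\}$ be compact. For large $N$ we have $u_N>\lambda$ on $x_0+F/N$, and the part of this set outside $E$ has measure $o(1/N)$.
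\end{proof}

\subsection{A Christoffel function estimate}
From here to the end of Section \ref{sec_end}, we assume that $\limsup\|L_n\|^{1/n}\le1$ and that the conclusion of part $(a)$ fails. Theorem \ref{SN} gives a set $E\subset\T$ with $m(E)>0$ and a constant $C_0$ such that
\begin{align}\label{weak}
m\{x\in E\colon\sup_n|L_nf(x)|>\lambda\}\le C_0\|f\|_1/\lambda.
\end{align}
For $j=1,2$ put $\Lambda_{n,j}(x)=\sup\{|L_nf(x)|\colon\|f\|_j\le1\}$. These functions are continuous, because bounded subsets of $\cT_n$ are equicontinuous.

\begin{lemma}\label{lem_christoffel}
For each $\delta>0$ there is $\lambda\ge1$ such that, for all $n$, the open set
\[
H_n=\{x\colon\Lambda_{n,1}(x)<\lambda n,\ \Lambda_{n,2}(x)<\lambda\sqrt n\}
\]
satisfies $m(E\setminus H_n)<\delta$.
\end{lemma}
\begin{proof}
Fix $s>0$, and put $B=\{x\in E\colon\Lambda_{n,1}(x)>s\}$ and $F=E\setminus B$. Suppose that $m(B)>0$, and let $d\sigma=\mathbf 1_B\Lambda_{n,1}^{-2}\,dm$. If $\|f\|_1\le1$, then $u=|L_nf|/\Lambda_{n,1}$ is at most $1$ on $B$. By \eqref{weak},
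\begin{align*}
\int|L_nf|^2\,d\sigma=\int_0^12\tau\,m\{x\in B\colon u(x)>\tau\}\,d\tau\le\frac{2C_0}{s}.
\end{align*}
Let $K(x)=\sup|p(x)|^2/\int|p|^2d\sigma$, where the supremum is over nonzero $p\in\cT_n$. This is the reciprocal Christoffel function of $\sigma$, so $\int K\,d\sigma=2n+1$. The last estimate implies $\Lambda_{n,1}^2\le2C_0K/s$. Integration against $\sigma$ gives
\begin{align}\label{measure_B}
m(B)\le6C_0n/s.
\end{align}

On $F$ we have $|L_nf|\le s$ whenever $\|f\|_1\le1$, so \eqref{weak} gives $\int_F|L_nf|^2\,dm\le2C_0s$. Write $L_nf(x)=\int L(x,t)f(t)\,d\mu(t)$, where $t\mapsto L(\cdot,t)$ is a bounded measurable map into $\cT_n$. The averages of this map over sets of positive $\mu$-measure lie in $\{L_nf\colon\|f\|_1\le1\}$. Hence its values lie in the closure of that set $\mu$-almost everywhere, and
\begin{align}\label{L2_kernel}
\int_F\Lambda_{n,2}^2\,dm=\int_\T\int_F|L(x,t)|^2\,dm(x)\,d\mu(t)\le2C_0s\,\mu(\T).
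\end{align}
With $s=\lambda n/2$, estimates \eqref{measure_B} and \eqref{L2_kernel} give $m(E\setminus H_n)\le C_0(12+\mu(\T))/\lambda$.
\end{proof}

\subsection{Growth in the complex plane}
Choose integers $l_n\to\infty$ such that $l_n=o(n)$ and $\log^+\|L_n\|=o(l_n)$. Put $[f]_n=\min(n\|f\|_1,\sqrt n\|f\|_2)$.

\begin{lemma}\label{lem_growth}
Let $0<\eps\le1$ and $\beta>0$. There are a constant $\lambda$ and sets $Z_n\subset E$ with $m(Z_n)<\beta$ such that, for all large $n$,
\begin{align*}
|L_nf(x+z)\cos^{2l_n}(z/2)|\le\lambda[f]_n\,e^{(n+l_n)h_\eps(z)},\quad x\in E\setminus Z_n,\ z\in\Cm,\ f\in L^1(\mu).
\end{align*}
\end{lemma}
\begin{proof}
Take $0<\delta<\min(m(E),\beta\eps/6)$, and let $\lambda$ and $H_n$ be as in Lemma \ref{lem_christoffel}. Choose a finite union $H_n'\subset H_n$ of closed nondegenerate arcs with $m(E\setminus H_n')<\delta$. Choose a finite union $U$ of open arcs with disjoint closures such that $m(U\triangle E)<\delta$. Finally, choose $\eta\in(0,1)$ so that $U_\eta=\{x\colon\dist(x,\T\setminus U)\ge\eta\}$ satisfies $m(U\setminus U_\eta)<\delta$.

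The complement of $G_n=H_n'\cup(\T\setminus U)$ has measure less than $2\delta$. Let $G_n^*$ be given by Lemma \ref{lem_green}, and put $Z_n=E\setminus(U_\eta\cap G_n^*)$. Then $m(Z_n)\le2\delta+4\delta/\eps<\beta$.

For $x\in E\setminus Z_n$ consider the polynomial
\[
p(t)=L_nf(t)\cos^{2l_n}\big((t-x)/2\big)\in\cT_{n+l_n}.
\]
On $H_n'$ we have $|p|\le\lambda[f]_n$. On $\T\setminus U$ we have
\[
|p|\le\|L_n\|\cos^{2l_n}(\eta/2)\|f\|_1\le\|f\|_1\le[f]_n
\]
for all $n$ beyond a threshold that does not depend on $x$ or $f$. Now apply \eqref{BW} and Lemma \ref{lem_green} to $G_n$.
\end{proof}

\subsection{Test functions}
For a Schwartz function $g$ on $\R$ and an integer $N\ge1$, put
\[
g_{N,x}(t)=\sum_{l\in\Z}g\big(N(t-x+2\pi l)\big).
\]
If $g\in\cS_k$, then $g_{N,x}\in\cT_{kN}$ by the Poisson summation formula. Let $w$ be the density of the absolutely continuous part of $\mu$ with respect to $dt$. At each Lebesgue point $x$ of $\mu$,
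\begin{align}\label{test_norm}
\limsup_{N\to\infty}N\|g_{N,x}\|_1\le w(x)\|g\|_{L^1(\R)}.
\end{align}

\begin{lemma}\label{lem_fixed}
If $g\in\cS_k$, then $N\dist^2_{L^2(\mu)}(g_{N,x},Y_{kN})$, as a function of $x$, tends to zero in measure.
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_d$ be an orthonormal basis of $\cT_{kN}\ominus Y_{kN}$ in $L^2(\mu)$. By \eqref{dimension_q}, $d=o(N)$. The Cauchy--Schwarz inequality gives
\begin{align*}
N\sum_{i=1}^d\Big|\int g_{N,x}\overline{e_i}\,d\mu\Big|^2\le N\|g_{N,x}\|_1\cdot\int|g_{N,x}|\sum_{i=1}^d|e_i|^2\,d\mu.
\end{align*}
By \eqref{test_norm}, the first factor on the right is bounded in $N$ for almost every $x$. The integral of the second factor against $dm(x)$ is at most $d\|g\|_{L^1(\R)}/(2\pi N)$, which tends to zero.
\end{proof}

\subsection{End of the proof of part $(a)$}\label{sec_end}
For each $k$ fix a countable $L^1$-dense subset $\mathcal D_k$ of $\cS_k$. Pass to a sequence of integers $N$ along which the convergence in Lemma \ref{lem_fixed} holds almost everywhere, for all $k$ and all $g\in\mathcal D_k$.

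For $k,j\ge1$, let $\lambda_{k,j}$ and $Z_n^{k,j}$ be given by Lemma \ref{lem_growth} with $\eps=1/j$ and $\beta=2^{-k-j-1}m(E)$. For each $N$ the set $\bigcup_{k,j}Z^{k,j}_{kN}$ has measure at most $m(E)/2$. By Fatou's lemma, the points of $E$ that avoid this set for infinitely many $N$ in our sequence form a set of positive measure. Choose such a point $x_0$ which is also a density point of $E$, a Lebesgue point of $\mu$, a point of convergence in Lemma \ref{lem_fixed} for all $k$ and $g\in\mathcal D_k$, and not a zero of $q$. From now on $N$ runs over the infinite set $\mathcal N$ of those terms of the sequence for which $x_0\notin\bigcup_{k,j}Z^{k,j}_{kN}$. We write $g_N=g_{N,x_0}$.

Note that $\cos^{2l_{kN}}(z/2N)\to1$ locally uniformly. By Lemma \ref{lem_growth} and \eqref{test_norm}, for each Schwartz function $g$ the entire functions $z\mapsto L_{kN}g_N(x_0+z/N)$ form a normal family, and
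\begin{align}\label{limit_growth}
\limsup_N|L_{kN}g_N(x_0+z/N)|\le\lambda_{k,j}\,k\,w(x_0)\|g\|_{L^1(\R)}\,e^{kh_{1/j}(z)},\quad j\ge1.
\end{align}
Fix a free ultrafilter $\mathcal U$ on $\mathcal N$, and define
\begin{align*}
A_kg(z)=\frac1{q(x_0)}\lim_{\mathcal U}L_{kN}g_N(x_0+z/N).
\end{align*}
The maps $A_k$ are linear. For a given $g$, the limits are attained locally uniformly along a subsequence of $\mathcal N$, which can be chosen common to all $k$. We check the conditions of Theorem \ref{thm_line}.

Property (i) follows from \eqref{limit_growth}. For (ii), regard $E$ as a subset of $[x_0-\pi,x_0+\pi]$ and apply Lemma \ref{lem_transfer} to $u_N=\max_{k\le k_0}|L_{kN}g_N|$. Use \eqref{weak} and \eqref{test_norm}, and let $k_0\to\infty$. This gives (ii) with $C=2\pi C_0w(x_0)/|q(x_0)|$.

For (iii), let $g\in\mathcal D_k$, and let $r_N\in\cT_{kN}$ be the component of $g_N$ orthogonal to $Y_{kN}$ in $L^2(\mu)$. Then $\sqrt N\|r_N\|_2\to0$ and
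\begin{align*}
L_{kN}g_N-qg_N=L_{kN}r_N-qr_N.
\end{align*}
Evaluate this identity at $x_0+s/N$ with $s\in\R$. The first term on the right tends to zero by Lemma \ref{lem_growth}, since $[r_N]_{kN}\to0$. The second tends to zero because $\mu\ge m$ implies $\max_\T|r_N|\le\sqrt{2kN+1}\,\|r_N\|_2$. Since $g_N(x_0+s/N)\to g(s)$, we obtain $A_kg=g$.

This contradicts Theorem \ref{thm_line} and the remark after it. Part $(a)$ is proved.

\subsection{Proof of part $(b)$}
Choose $c>0$ with $\sup_ne^{-2cn}\|L_n\|=\infty$. By the uniform boundedness principle, there is $f\in L^1(\mu)$ such that $\max_\T|L_nf|\ge e^{2cn}$ for infinitely many $n$. Let $F_\lambda=\{x\colon\sup_n|L_nf(x)|\le\lambda\}$, and suppose that this compact set is nonempty. Take one of the above $n$ with $e^{cn}>2\lambda$, and let $G$ be the closure of $\{|L_nf|<2\lambda\}$. It is a finite union of closed nondegenerate arcs containing $F_\lambda$.

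By \eqref{BW}, there is a real $x$ with $\Gamma(x)\ge c$. Then \eqref{harnack} gives
\begin{align*}
c\le\Gamma(x+ic/2)\le c/2+\gamma\coth(c/4).
\end{align*}
Hence $\capa F_\lambda\le e^{-\gamma/2}\le\exp\big(-\frac c4\tanh\frac c4\big)$. This bound does not depend on $\lambda$, and capacity is continuous along increasing unions of Borel sets. So $\capa\bigcup_\lambda F_\lambda<1$. Since sets of full measure have capacity one, the last assertion of the theorem follows as well.\qed

\section{Projections on the real line. Proof of Theorem \ref{thm_line}}\label{sec_line}

Suppose that operators $A_k$ with properties (i)--(iii) exist. We construct from them a projection $T$ onto the Hardy space $H^1$ of the upper half-plane $\Cm_+$. We then prove incompatible upper and lower bounds for its Lebesgue function.

\subsection{Preliminaries}
Put
\begin{align*}
T_kg(z)=e^{ikz}A_kg(z),\qquad T^*g(z)=\sup_k|T_kg(z)|.
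\end{align*}
Let $z(v)=i(1+v)/(1-v)$ be the conformal map of the unit disc onto $\Cm_+$. In this section $m$ denotes the normalized Lebesgue measure on the circle $|\zeta|=1$.

\begin{lemma}\label{lem_hardy}
There is a constant $C_1$ such that, for $g\in L^1(\R)$, $z\in\Cm_+$ and $0<r<1$,
\begin{align}
T^*g(z)&\le C_1\|g\|_1/\Im z,\label{point_bound}\\
\int T^*g(z(r\zeta))^{1/2}\,dm(\zeta)&\le(C_1\|g\|_1)^{1/2}.\label{mean_bound}
\end{align}
\end{lemma}
\begin{proof}
Let $P_z$ be the Poisson measure of $z\in\Cm_+$ on $\R$. By (i), the function $F=T_kg$ is entire of exponential type, and $\limsup_{y\to+\infty}y^{-1}\log|F(iy)|\le0$. By (ii), $\int_\R\log^+|F|\,dt<\infty$. For such functions $\log|F(z)|\le\int\log|F|\,dP_z$, see Section III.G in \cite{Koosis}. Jensen's inequality now gives
\begin{align*}
T^*g(z)^{1/2}\le U(z),\qquad U(z)=\int_\R T^*g(t)^{1/2}\,dP_z(t).
\end{align*}
The density of $P_z$ is at most $1/(\pi\Im z)$. Since $T^*g=\sup_k|A_kg|$ on $\R$, property (ii) yields
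\begin{align*}
U(z)\le\int_0^\infty\min\Big(1,\frac{C\|g\|_1}{\pi\lambda^2\Im z}\Big)\,d\lambda=\Big(\frac{4C\|g\|_1}{\pi\Im z}\Big)^{1/2}.
\end{align*}
This proves \eqref{point_bound} with $C_1=4C/\pi$. The function $U$ is harmonic, so its mean over the circle $\{z(r\zeta)\}$ equals $U(i)$. This proves \eqref{mean_bound}.
\end{proof}

Fix a free ultrafilter $\mathcal V$ on the positive integers, and define
\begin{align*}
Tg(z)=\lim_{\mathcal V}T_k(e^{-ikt}g)(z),\quad z\in\Cm_+.
\end{align*}
The map $T$ is linear. By \eqref{point_bound} and Montel's theorem, $Tg$ is analytic and $|Tg(z)|\le C_1\|g\|_1/\Im z$.

Let $h(t)=\int\varphi(\xi)e^{i\xi t}\,d\xi$ with $\varphi\in C_c^\infty(0,\infty)$. Then $e^{-ikt}h\in\cS_k$ for large $k$, and (iii) gives $Th=h$. Such functions are dense in $H^1$, so
\begin{align}\label{reproduce}
Th=h,\quad h\in H^1.
\end{align}
Let $\rho(t)=1/(\pi(1+t^2))$. The Lebesgue function of $T$ that we need is
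\begin{align*}
\Phi(z)=\sup\{|T(\psi\rho)(z)|\colon\|\psi\|_\infty\le1\}.
\end{align*}
It is lower semicontinuous and bounded by $C_1/\Im z$.

\subsection{Upper bound}
\begin{lemma}\label{lem_upper}
For all $0<r<1$ we have $\int\Phi(z(r\zeta))^{1/2}\,dm(\zeta)\le2C_1^{1/2}$.
\end{lemma}
\begin{proof}
Let $I_{t,j}=j\mathbf 1_{[t,t+1/j]}$. Put $\kappa_k(z,t)=\lim_{j}T_kI_{t,j}(z)$ when this limit exists, and $\kappa_k(z,t)=0$ otherwise. This is a Borel function of $(z,t)$. By \eqref{point_bound} and Lebesgue's differentiation theorem, for each $z$ the limit exists for almost every $t$, and
\begin{align*}
T_kg(z)=\int\kappa_k(z,t)g(t)\,dt,\qquad|\kappa_k(z,t)|\le C_1/\Im z.
\end{align*}
Let $t_1,\dots,t_M$ be independent random points with density $\rho$, and put
\begin{align*}
X_M(z)=\sup_k\Big|\frac1M\sum_{i=1}^M\kappa_k(z,t_i)\Big|.
\end{align*}
The functions $g_j=M^{-1}\sum_iI_{t_i,j}$ have norm one, and for each $z$ we have $X_M(z)\le\liminf_jT^*g_j(z)$ almost surely. By \eqref{mean_bound} and the theorems of Fatou and Fubini,
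\begin{align}\label{random_mean}
\int\mathbb E\,X_M(z(r\zeta))^{1/2}\,dm(\zeta)\le C_1^{1/2}.
\end{align}
We claim that
\begin{align}\label{claim}
\Phi(z)^{1/2}\le2\liminf_{M\to\infty}\mathbb E\,X_M(z)^{1/2},\quad z\in\Cm_+.
\end{align}
The lemma follows from \eqref{random_mean}, \eqref{claim} and Fatou's lemma.

To prove the claim, fix $z$ and $\psi$ with $|\psi|\le1$ and $b=|T(\psi\rho)(z)|>0$. Let $k\to\infty$ along a sequence for which $|T_k(e^{-ikt}\psi\rho)(z)|\to b$. Consider the nonnegative functions
\begin{align*}
\rho_{k,\theta}(t)=\rho(t)\big(1+\Re(e^{i\theta}e^{-ikt}\psi(t))\big).
\end{align*}
The map $\theta\mapsto T_k\rho_{k,\theta}(z)$ is a trigonometric polynomial whose coefficient at $e^{i\theta}$ is $\frac12T_k(e^{-ikt}\psi\rho)(z)$. Choose $\theta_k$ at which its modulus is maximal, and let $\rho_k$ be $\rho_{k,\theta_k}$ divided by its integral. These integrals tend to one by the Riemann--Lebesgue lemma. Therefore
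\begin{align}\label{tilted_mean}
\liminf_k|T_k\rho_k(z)|\ge b/2.
\end{align}

Fix $M$. Let $\mathbb P$ and $\mathbb P_k$ be the probability measures on $\R^M$ with densities $\prod_i\rho(t_i)$ and $\prod_i\rho_k(t_i)$. Let $B\subset\R^M$ be the set where $X_M(z)\le b/4$; it does not depend on $k$. Under $\mathbb P_k$, the random variable $M^{-1}\sum_i\kappa_k(z,t_i)$ has mean $T_k\rho_k(z)$ and variance at most $C_1^2/(M(\Im z)^2)$. On $B$ its modulus is at most $b/4$. By \eqref{tilted_mean} and Chebyshev's inequality,
\begin{align*}
\limsup_k\mathbb P_k(B)\le\frac{16C_1^2}{Mb^2(\Im z)^2}.
\end{align*}

On the other hand, expand the product $\prod_i\rho_{k,\theta_k}(t_i)$. Apart from $\prod_i\rho(t_i)$, each term is a unimodular constant times $\Psi(t_1,\dots,t_M)\exp(ik\sum_i\sigma_it_i)$. Here $\Psi\in L^1(\R^M)$ does not depend on $k$, and $\sigma$ is a nonzero vector in $\{0,\pm1\}^M$. The integral of such a term over $B$ tends to zero by the Riemann--Lebesgue lemma. So $\mathbb P_k(B)\to\mathbb P(B)$.

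It follows that $\mathbb P(X_M(z)\le b/4)\to0$ as $M\to\infty$, whence $\liminf_M\mathbb E\,X_M(z)^{1/2}\ge b^{1/2}/2$. Taking the supremum over $\psi$ gives \eqref{claim}.
\end{proof}

\subsection{Lower bound}
\begin{lemma}\label{lem_lower}
For all $0<r<1$ we have
\begin{align*}
\exp\int\log^+\Phi(z(r\zeta))\,dm(\zeta)\ge\frac1{16\pi}\log\frac1{1-r}.
\end{align*}
\end{lemma}
\begin{proof}
For $j\in\Z$ put
\begin{align*}
f_j(t)=\Big(\frac{t-i}{t+i}\Big)^j\frac1{(t+i)^2},\qquad F_j(v)=Tf_j(z(v)).
\end{align*}
Each $F_j$ is analytic in the unit disc. For $j\ge0$ we have $f_j\in H^1$, so \eqref{reproduce} gives $F_j(v)=-v^j(1-v)^2/4$.

The sums $\sum_{1\le|j|\le J}e^{ij\theta}/j=2i\sum_{j=1}^J(\sin j\theta)/j$ are bounded by $4$. Hence $|\sum_{1\le|j|\le J}\zeta^{-j}f_j/j|\le4\pi\rho$ on $\R$ whenever $|\zeta|=1$. By the definition of $\Phi$,
\begin{align*}
\Big|\sum_{1\le|j|\le J}\frac{\zeta^{-j}}{j}F_j(r\zeta)\Big|\le4\pi\Phi(z(r\zeta)).
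\end{align*}
Let $O$ be the outer function in the disc with $O(0)>0$ and $|O(\zeta)|=1/\max(1,\Phi(z(r\zeta)))$. Multiply the last sum by $O(\zeta)$ and integrate over the circle. The terms with $j<0$ are bounded analytic functions vanishing at the origin, so they contribute zero. The term with $j>0$ contributes $-O(0)r^j/(4j)$. Thus
\begin{align*}
\frac{O(0)}4\sum_{j=1}^J\frac{r^j}{j}\le4\pi.
\end{align*}
Let $J\to\infty$, and note that $1/O(0)$ is the left-hand side of the inequality in the lemma.
\end{proof}

\subsection{End of the proof}
Since $\log^+\Phi\le2\Phi^{1/2}$, Lemma \ref{lem_upper} shows that the left-hand side in Lemma \ref{lem_lower} is bounded in $r$. The right-hand side tends to infinity as $r\to1$. This contradiction proves Theorem \ref{thm_line}.\qed

\section{Orthogonal polynomials. Proof of Theorem \ref{thm_op}}\label{sec_op}

Suppose that the theorem fails, and put $d\nu=e^{t^2}d\mu$. The operators $S_n$ are bounded from $L^1(\nu)$ to the polynomials of degree less than $n$. By Theorem \ref{SN}, there is a set $E\subset\{w>0\}$ with $|E|>0$ such that
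\begin{align}\label{weak_op}
|\{x\in E\colon\sup_n|S_nf(x)|>\lambda\}|\le C\|f\|_{L^1(\nu)}/\lambda.
\end{align}
Choose a density point $\xi\in E$ that is a Lebesgue point of $\mu$, and let $\tau_n$ be as in Theorem \ref{ELS}. Since $\mu$ is determinate and $\mu(\{\xi\})=0$, the sequence $\tau_n$ increases to infinity \cite{Akhiezer}. Theorem \ref{ELS} shows that if $n\to\infty$ and $\tau_n/N\to a\in[0,\infty)$, then, locally uniformly,
\begin{align}\label{sine}
\frac{w(\xi)}NK_n\Big(\xi+\frac sN,\xi+\frac tN\Big)\to\frac{\sin\pi a(s-t)}{\pi(s-t)}.
\end{align}

We first check that $\tau_n/\tau_{n+1}\to1$. Otherwise $\tau_n/\tau_{n+1}\to a<1$ along a subsequence. Apply \eqref{sine} with $N=\tau_{n+1}$ to $K_{n+1}$ and to $K_n$. The difference of these kernels is $p_n(x)p_n(t)$, which has rank one. So the function $R(u)=(\sin\pi u-\sin\pi au)/(\pi u)$ satisfies $R(u)^2=R(0)^2=(1-a)^2$ for all real $u$. This is impossible, because $R(u)\to0$ as $u\to\infty$.

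Let $n(k,N)$ be the least $n$ with $\tau_n\ge kN/\pi$. By the previous paragraph, $\tau_{n(k,N)}/N\to k/\pi$ as $N\to\infty$. For $g\in C_c(\R)$ put $f_N(t)=g(N(t-\xi))$. Since $\xi$ is a Lebesgue point of $\mu$, we have $N\|f_N\|_{L^1(\nu)}\to e^{\xi^2}w(\xi)\|g\|_1$, and \eqref{sine} gives
\begin{align*}
S_{n(k,N)}f_N\Big(\xi+\frac sN\Big)\to A_kg(s)=\int_\R\frac{\sin k(s-t)}{\pi(s-t)}\,g(t)\,dt
\end{align*}
locally uniformly in $s$. Apply Lemma \ref{lem_transfer} to $u_N=\max_{k\le k_0}|S_{n(k,N)}f_N|$, use \eqref{weak_op}, and let $k_0\to\infty$. We find that the Dirichlet integrals $A_k$ satisfy condition (ii) of Theorem \ref{thm_line}. They also satisfy (i) and (iii), which is a contradiction.\qed

\section{Convergent projections. Proof of Theorem \ref{thm_conv} and the corollaries}\label{sec_conv}

We may assume that $\Omega\ne\varnothing$. Put $c=-\frac29\log\capa\Omega>0$. The construction uses the fact that frequencies slightly above $n$ can be approximated on $\Omega$ by elements of $\cT_n$.

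\begin{lemma}\label{lem_approx}
Let $G\subset\Omega$ be a finite union of closed nondegenerate arcs. There is a constant $C_G$ such that
\begin{align*}
\min_{p\in\cT_n}\max_{t\in G}|e^{ijt}-p(t)|\le C_Ge^{-cn},\quad n\ge1,\ |j|\le(1+c)n.
\end{align*}
\end{lemma}
\begin{proof}
Let $\gamma$ and $\Gamma$ be as in Section \ref{sec_green}. Then $\gamma\ge9c$, and \eqref{harnack} gives $\Gamma\ge1+3c$ on the lines $|\Im z|=1$. Let $\sigma$ be a complex measure on $G$ of total variation at most one that annihilates $\cT_n$, and put $\sigma_j=\int e^{-ijt}\,d\sigma(t)$. By duality, it suffices to show that $|\sigma_j|\le C_Ge^{-cn}$ for $|j|\le(1+c)n$. The function
\begin{align*}
F(z)=\int\frac{d\sigma(t)}{1-e^{i(z-t)}}
\end{align*}
is analytic off $G$. It equals $\sum_{j>n}\sigma_je^{ijz}$ for $\Im z>0$, and $-\sum_{j<-n}\sigma_je^{ijz}$ for $\Im z<0$. So $\log|F|+n\Gamma$ is subharmonic off $G$ and tends to $-\infty$ as $|\Im z|\to\infty$.

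The set $\{\Gamma=c\}$ is compact in the cylinder and disjoint from $G$. On it $|F|\le C_G$, with $C_G$ independent of $n$ and $\sigma$. The maximum principle gives $|F|\le C_Ge^{-n(\Gamma-c)}$ on $\{\Gamma>c\}$. In particular, $|F|\le C_Ge^{-(1+2c)n}$ for $|\Im z|=1$. Taking Fourier coefficients on these two lines, we get $|\sigma_j|\le C_Ge^{|j|-(1+2c)n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conv}]
Write $\Omega$ as an increasing union of sets $G_i$ as in Lemma \ref{lem_approx}. Choose $i(n)\to\infty$ so slowly that $C_{G_{i(n)}}\le e^{cn/2}$ for large $n$. Let $p_{n,j}\in\cT_n$ be a best uniform approximation to $e^{ijt}$ on $G_{i(n)}$. Take a smooth function $\chi$ with $0\le\chi\le1$ that is supported in $[-1-c,1+c]$ and equals one on $[-1,1]$. Put
\begin{align*}
V_nf(t)&=\sum_j\chi(j/n)\hat f(j)e^{ijt},\\
L_nf(t)&=\sum_{|j|\le n}\hat f(j)e^{ijt}+\sum_{|j|>n}\chi(j/n)\hat f(j)p_{n,j}(t).
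\end{align*}
Then $L_n$ is a bounded projection of $L^1(\T)$ onto $\cT_n$. By Lemma \ref{lem_approx}, $|L_nf-V_nf|=O(ne^{-cn/2})$ on $G_{i(n)}$. The operator $V_n$ is a convolution with the periodization of a dilated Schwartz function, so $V_nf(x)\to f(x)$ at every Lebesgue point of $f$. Each point of $\Omega$ belongs to $G_{i(n)}$ for large $n$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sets}]
Assume $(a)$, and let $f$ be given by Theorem \ref{thm_div}. Up to a null set, $E$ is contained in $\{\sup_n|L_nf|<\infty\}$. The latter set is null or has capacity less than one, so $(b)$ holds. Conversely, by Choquet's capacitability theorem, a Borel set of capacity less than one lies in an open set of capacity less than one. So $(b)$ implies $(a)$ by Theorem \ref{thm_conv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_bases}]
Let $N(n)$ be the largest $N$ such that $t_1,\dots,t_N\in\cT_n$, and let $L_n$ be the partial sum operator of order $N(n)$. It fixes a subspace of dimension $N(n)=(2-o(1))n$, so Theorem \ref{thm_div} applies. In the orthonormal case $\|L_n\|\le\max_x\sum_{k\le N(n)}|t_k(x)|^2\le2n+1$, so we are in case $(a)$.
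\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_interval}]
Let $\mu$ be the even measure on $\T$ whose image under $x\mapsto\cos x$ is $\nu$. For $f\in L^1(\mu)$ define $f_1,f_2\in L^1(\nu)$ by
\begin{align*}
f_1(\cos x)=\frac{f(x)+f(-x)}2,\qquad f_2(\cos x)=\frac{f(x)-f(-x)}2\sin x,
\end{align*}
and put $L_nf(x)=(Q_{n-1}f_1)(\cos x)\sin x+(Q_{n-1}f_2)(\cos x)$. Then $L_n$ is bounded from $L^1(\mu)$ to $\cT_n$, and $L_np=p\sin x$ for $p\in\cT_{n-2}$. So \eqref{dimension_q} holds with $q=\sin x$. By Section \ref{sec_rescale}, some sequence $L_nf$ is unbounded on a set of positive measure. The same is then true of $Q_nf_1$ or of $Q_nf_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Akhiezer}
N.~I. Akhiezer. {\em The classical moment problem}. Oliver \& Boyd, Edinburgh, 1965.

\bibitem{Alexits}
G.~Alexits. {\em Convergence problems of orthogonal series}. Pergamon Press, New York, 1961.

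\bibitem{Badkov}
V.~M. Badkov. Convergence in the mean and almost everywhere of Fourier series in polynomials orthogonal on an interval. {\em Math. USSR-Sb.}, 24(2):223--256, 1974.

\bibitem{Bochkarev75}
S.~V. Bochkarev. A Fourier series in an arbitrary bounded orthonormal system that diverges on a set of positive measure. {\em Mat. Sb.}, 98(140):436--449, 1975.

\bibitem{Bochkarev18}
S.~V. Bochkarev. An abstract Kolmogorov theorem, and an application to metric spaces and topological groups. {\em Mat. Sb.}, 209(11):32--59, 2018.

\bibitem{Devdariani}
N.~Devdariani. Divergent Fourier series with respect to biorthonormal systems in function spaces near $L^1$. arXiv:2601.20685, 2026.

\bibitem{DL}
R.~A. DeVore and G.~G. Lorentz. {\em Constructive approximation}. Springer, Berlin, 1993.

\bibitem{ELS}
B.~Eichinger, M.~Luki\'c, and B.~Simanek. An approach to universality using Weyl $m$-functions. arXiv:2108.01629.

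\bibitem{EV}
P.~Erd\H{o}s and P.~V\'ertesi. On the almost everywhere divergence of Lagrange interpolatory polynomials for arbitrary system of nodes. {\em Acta Math. Acad. Sci. Hungar.}, 36:71--89, 1980.

\bibitem{GR}
J.~Garc\'ia-Cuerva and J.~L. Rubio de Francia. {\em Weighted norm inequalities and related topics}. North-Holland, Amsterdam, 1985.

\bibitem{Halasz}
G.~Hal\'asz. On projections into the space of trigonometric polynomials. {\em Acta Sci. Math. (Szeged)}, 57:353--366, 1993.

\bibitem{Kazarian}
K.~S. Kazarian. On some questions in the theory of orthogonal series. {\em Mat. Sb.}, 119(161):278--294, 1982.

\bibitem{Kolmogorov}
A.~Kolmogoroff. Une s\'erie de Fourier--Lebesgue divergente presque partout. {\em Fund. Math.}, 4:324--328, 1923.

\bibitem{Koosis}
P.~Koosis. {\em The logarithmic integral. I}. Cambridge University Press, Cambridge, 1988.

\bibitem{Lubinsky}
D.~S. Lubinsky. Universality limits in the bulk for arbitrary measures on compact sets. {\em J. Anal. Math.}, 106:373--394, 2008.

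\bibitem{MNT}
A.~M\'at\'e, P.~Nevai, and V.~Totik. Szeg\H{o}'s extremum problem on the unit circle. {\em Ann. of Math. (2)}, 134(2):433--453, 1991.

\bibitem{Newman}
D.~J. Newman. The nonexistence of projections from $L^1$ to $H^1$. {\em Proc. Amer. Math. Soc.}, 12:98--99, 1961.

\bibitem{Nikishin}
E.~M. Nikishin. Resonance theorems and superlinear operators. {\em Russian Math. Surveys}, 25(6):125--187, 1970.

\bibitem{Obermaier}
J.~Obermaier. A continuous function space with a Faber basis. {\em J. Approx. Theory}, 125:303--312, 2003.

\bibitem{Pollard}
H.~Pollard. The convergence almost everywhere of Legendre series. {\em Proc. Amer. Math. Soc.}, 35:442--444, 1972.

\bibitem{Privalov}
A.~A. Privalov. On the growth of the degrees of polynomial bases and the approximation of trigonometric projectors. {\em Mat. Zametki}, 42(2):207--214, 1987.

\bibitem{Ransford}
T.~Ransford. {\em Potential theory in the complex plane}. Cambridge University Press, Cambridge, 1995.

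\bibitem{Saks}
S.~Saks. Sur les fonctionnelles de M.~Banach et leur application aux d\'eveloppements des fonctions. {\em Fund. Math.}, 10:186--196, 1927.

\bibitem{ST}
H.~Stahl and V.~Totik. {\em General orthogonal polynomials}. Cambridge University Press, Cambridge, 1992.

\bibitem{Stein}
E.~M. Stein. On limits of sequences of operators. {\em Ann. of Math. (2)}, 74:140--170, 1961.

\bibitem{Tao}
T.~Tao. Local Bernstein theory, and lower bounds for Lebesgue constants. arXiv:2603.21453, 2026.

\bibitem{Totik}
V.~Totik. Asymptotics for Christoffel functions for general measures on the real line. {\em J. Anal. Math.}, 81:283--303, 2000.

\bibitem{Ulyanov}
P.~L. Ul'yanov. Kolmogorov and divergent Fourier series. {\em Russian Math. Surveys}, 38(4):57--100, 1983.

\end{thebibliography}

\end{document}
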